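\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\M{\mathbb M}
\def\cN{\mathcal N}
\def\dist{\operatorname{dist}}
\def\wh{\widehat}

\title{Random Lipschitz maps into trees and the loop $O(n)$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The level lines of a random $1$-Lipschitz map from the triangular lattice to the $n$-regular tree form the \emph{loop $O(n)$ model}. For $n=2$ the target is $\Z$, and the uniformly random map is known to be rough. We prove that it is localized for every $n\ge3$. More generally, for every integer $n\ge 3$ and every edge weight $x>0$, no periodic Gibbs measure of the loop $O(n)$ model on the hexagonal lattice has macroscopic loops. This was known when $n$ is large or $x$ is small.
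\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

\noindent
A Kirszbraun-type theorem says that a Lipschitz map with prescribed values exists. Statistical mechanics asks the next question: what does a typical such map look like? For maps from a planar lattice to $\Z$ the answer is known in many cases. Much less is known once the target is allowed to branch.

Chandgotia, Pak and Tassy~\cite{CPT} characterized the graphs into which all partial Lipschitz maps on $\Z^d$ extend. One of their aims was to understand the Gibbs measures on such spaces of maps, and trees are their basic example. In this paper we show that on the triangular lattice branching changes the picture completely. A random Lipschitz map into a regular tree of degree at least three stays at a bounded expected distance from one vertex.

The same result can be read as a theorem about loops. It is a long-standing prediction, going back to the work of Nienhuis~\cite{Nie}, that the loop $O(n)$ model has macroscopic loops only when $n\le 2$. We confirm this for all integers $n\geq 3$ and all edge weights, in every periodic Gibbs measure.

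\subsection{Main results}
Let $\T$ be the triangular lattice with edges of length one, drawn so that it contains the horizontal axis. A \emph{loop configuration} is a subgraph $\omega$ of the dual hexagonal lattice in which all degrees are $0$ or $2$. It is a disjoint union of \emph{curves}, each of which is a loop or a bi-infinite path.

Fix $n,x>0$. A probability measure $\P$ on loop configurations is a \emph{Gibbs measure of the loop $O(n)$ model} if, for every finite set $V$ of edges, the conditional probability of $\omega$ given its restriction to the complement of $V$ is proportional to
$$
x^{|\omega\cap V|}\; n^{\#\{\text{loops of $\omega$ which meet }V\}}.
$$
It is \emph{periodic} if it is invariant under a group of translations of finite index. Every limit point of the model on large tori is such a measure, see $\S$\ref{ss:col}.

\begin{thm}[Main theorem]\label{t:main}
Let $n\ge 3$ be an integer, let $x>0$, and let $\P$ be a periodic Gibbs measure of the loop $O(n)$ model. Then almost surely there is no bi-infinite path, and the expected number of loops surrounding any vertex of $\T$ is finite. Moreover, there are $C,c>0$ such that
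$$
\P\bigl(\text{some loop surrounds the disc of radius $R$ around the origin}\bigr)\,\le\, C R^{-c}\qquad\text{for all } R\ge1.
$$
\end{thm}

Let $T_n$ denote the $n$-regular tree. A map between graphs is \emph{Lipschitz} if it sends adjacent vertices to equal or adjacent vertices. A probability measure on Lipschitz maps $\T\to T_n$ is \emph{Gibbs} if, given the values outside any finite set, all Lipschitz extensions are equally likely.

\begin{corollary}\label{c:tree}
Let $n\ge3$. For every vertex $v\in T_n$ there is a translation-invariant Gibbs measure on Lipschitz maps $\Phi:\T\to T_n$ with $\E\dist(\Phi(0),v)<\infty$. These measures are mutually singular.
\end{corollary}

Both statements concern a sharp threshold. For $n=2$ and $x=1$ there are loops at all scales, and the variance of $\Phi$ grows logarithmically~\cite{GM1}. The full prediction for $n>2$ is that the lengths of loops have exponential tails. We do not prove this, see $\S$\ref{ss:exp}.

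\subsection{Structure of the paper}
Section~\ref{s:back} describes earlier work and the idea of the proof. In Section~\ref{s:mirror} we show that every periodic Gibbs measure is reflection positive in all three directions of the lattice. Only the statements of Lemma~\ref{l:col} and Proposition~\ref{p:mirror} are used afterwards. We prove Theorem~\ref{t:main} in Section~\ref{s:proof}. Section~\ref{s:appl} contains the applications to Lipschitz maps, and Section~\ref{s:fin} lists some open problems.

\section{Motivation and background}\label{s:back}

Trees are Helly graphs. Equivalently, every map from a subset of a connected graph to a tree which does not increase distances extends to a Lipschitz map on the whole graph, see~\cite[$\S$2]{CPT} and~\cite{BC}. We call this the \emph{Kirszbraun property}. It underlies the variational principle of Menz and Tassy for maps into regular trees~\cite{MT}, see also~\cite{LT}. A variational principle determines the random map on the macroscopic scale, but does not say whether a flat piece is rough or smooth. For the target $\Z$ this distinction is central to the classification of Gibbs measures~\cite{She}, and the flat phase of homomorphisms $\Z^2\to\Z$ is rough~\cite{CPST}.

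On the triangular lattice the level lines of a Lipschitz map into $T_n$ do not branch. Given the value outside a loop, there are $n$ choices for the value inside. This is the loop $O(n)$ model with $x=1$, see the lectures~\cite{PS} for this correspondence and for the predicted phase diagram. Macroscopic loops are known to exist in large parts of the range $1\le n\le2$, see~\cite{DGPS,GM1,GL}. For $n=2$ and $1/\sqrt2\le x\le1$, convergence to the Gaussian free field is the subject of the recent preprint~\cite{OAI}.

For $n>2$ the closest results known to us are the following two. Duminil-Copin, Peled, Samotij and Spinka~\cite{DPSS} proved exponential decay for all $x$ when $n$ is sufficiently large. Glazman and Manolescu~\cite{GM2} proved it for $n>1$ and $x<1/\sqrt3+\varepsilon(n)$. Neither result covers uniformly random maps into $T_3$. One difficulty is that for large $x$ the loops are expected to order in a three-periodic pattern, as they provably do for large $n$, so the model is not in a single phase.

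Our proof labels the regions between the curves by the vertices of an $n$-regular graph $H$, in the manner of Pasquier~\cite{Pas}. We choose $H$ to have two features. First, it carries a bounded harmonic function of finite energy, which is possible because $n\geq3$. If loops occurred at all scales, reflection positivity would force this bounded field to be harmonic in the plane. By Liouville's theorem, large loops would then have to spread thinly and evenly over the region they visit. Second, $H$ has a double edge. The choice between its two copies has an $SU(2)$ symmetry, which forces averages of an associated integer height to be close to integers. These two conclusions are incompatible.

Several ingredients are adapted from elsewhere. Reflection positivity and chessboard estimates come from~\cite{FILS}, and their use for a whole reflection group follows the idea of~\cite{CL}. Replacing an equilibrium state by a Markov chain of slabs appears in~\cite{Kui,GKS}. Spectral representations in several directions are used in~\cite{AD,Qiu}, and harmonicity of height correlations is derived from a spectral representation in~\cite{DKLM}. The averaging over scales is Patterson's device~\cite{Pat}. The relation between loops and $SU(2)$ is as in~\cite{AN}. Proposition~\ref{p:twist} combines the twist operator of~\cite{LSM} with the simple connectedness of $SU(2)$, and was suggested by the quantization of the level in current algebra~\cite{Wit}.

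\section{Equilibrium states and mirrors}\label{s:mirror}

\subsection{Colorings}\label{ss:col}
From now on $n\geq3$ is an integer and $x>0$. A \emph{coloring} assigns to each edge of $\T$ a color in $\{0,1,\dots,n\}$, so that the three colors of every triangle are $0,j,j$ for some $j\ge0$. Equivalently, it is a loop configuration in which every curve has a nonzero color. Fix a proper coloring of the edges of $T_n$ by $1,\dots,n$. Then a coloring of $\T$ together with one value $\Phi(0)$ is the same as a Lipschitz map $\Phi:\T\to T_n$. Each edge of nonzero color has weight $x$.

A \emph{state} is a periodic probability measure $\mu$ on colorings. Its free energy is
$$
F(\mu)\,=\,h(\mu)+\rho(\mu)\log x,
$$
where $h$ is the entropy per vertex and $\rho$ is the mean number of edges of nonzero color per vertex. The function $F$ is affine, and it is upper semicontinuous on states with a given period. Let $F_*$ be its maximum, and call $D(\mu)=F_*-F(\mu)$ the \emph{deficit}. A state with deficit zero is an \emph{equilibrium state}. By the Lanford--Ruelle theorem \cite[Thm.~4.2]{Rue}, every equilibrium state has the \emph{Gibbs property}: given the colors outside a finite set, the possible colorings of this set have probabilities proportional to their weights.

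\begin{lemma}\label{l:col}
Let $\P$ be a periodic Gibbs measure of the loop $O(n)$ model. Almost surely there is at most one bi-infinite path. Giving the curves independent uniform colors in $\{1,\dots,n\}$ produces an equilibrium state.
\end{lemma}

\begin{proof}
View the curves as the domain walls of spins $\pm1$ on $\T$, with a uniformly random global sign. Flipping one spin changes the weight by a bounded factor. A periodic measure with this finite energy property has at most one infinite cluster of each sign~\cite{BK}. Two bi-infinite paths would give three infinite clusters, which proves the first claim.

Let $V$ be the set of edges in a rhombus of side $N$. Let $Z_V$ be the total weight of all colorings of $V$, so that $\log Z_V\ge F_*N^2-O(N)$. Let $Z_V^\omega$ be the normalizing constant of the loop model in $V$, given $\omega$ outside. Any loop configuration in $V$ can be made compatible with $\omega$ by resetting $O(N)$ spins, so $Z_V^\omega\ge e^{-O(N)}Z_V$. By the definition of a Gibbs measure, $\E\log Z_V^\omega$ is the conditional entropy of the curves in $V$ plus the expected logarithm of their weight. The colors turn the factor $n$ per loop into entropy, up to an error $O(N)$. Dividing by $N^2$ gives $F\ge F_*$.
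\end{proof}

The first paragraph also applies to any limit point of the model on large tori. The conditional probabilities which define a Gibbs measure are continuous at configurations with at most one bi-infinite path. Therefore such a limit point is a translation-invariant Gibbs measure.

A \emph{mirror} is a straight line which is a union of edges of $\T$. The rest of this section is devoted to the following result.

\begin{prop}\label{p:mirror}
Every equilibrium state is invariant under the reflection in every mirror. Moreover, the colorings of the two sides of a mirror are conditionally independent given the colors on the mirror.
\end{prop}

\subsection{Folding}
A \emph{marked state} is a periodic joint law of a coloring $\omega$ and a field $\lambda$ which assigns $0$ or $1$ to every triangle. Its deficit is defined as above, with the conditional entropy $h(\omega\,|\,\lambda)$ in place of $h$. It is nonnegative, affine, and lower semicontinuous for a given period. A state is regarded as a marked state with $\lambda\equiv0$.

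Fix a direction and number its mirrors consecutively as $\ell_m$, $m\in\Z$. A \emph{walk} is a map $X:\Z\to\Z$ with $X(0)$ even, whose increments form a periodic sequence taking both values $\pm1$ and no others. It defines a piecewise isometry $g$ of the plane, which moves points perpendicularly to the mirrors and sends $\ell_m$ onto $\ell_{X(m)}$. The turning points of $X$ cut the plane into \emph{slabs}. On each slab $g$ agrees with a symmetry of $\T$.

The \emph{fold} of a marked state along $X$ is the marked state $(\omega',\lambda')$ defined as follows. Put $\lambda'=\lambda\circ g$. Given $\lambda'$, the coloring $\omega'$ has on each closed slab the conditional law of $\omega\circ g$, and the slabs form a Markov chain. That is, the two sides of a mirror separating two slabs are independent given $\lambda'$ and the colors on this mirror. If $X$ is the identity on an interval and runs back and forth across it forever, we say that we \emph{fold onto} the corresponding strip.

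\begin{lemma}\label{l:fold}
\textup{(i)} Every fold of an equilibrium state is an equilibrium state.

\noindent\textup{(ii)} Cut the plane by mirrors into parallel strips of equal width. The average deficit of the folds of a marked state $\mu$ onto these strips is at most $D(\mu)$.
\end{lemma}

\begin{proof}
In this proof entropies and densities are taken per unit length along the mirrors. Let $e_m$ be $\log x$ times the density of edges of nonzero color in the closed strip between $\ell_m$ and $\ell_{m+1}$, where edges on its boundary count one half. Let $u_m$ be $e_m$ plus the entropy of this strip given $\lambda$ and all colors on and below $\ell_m$. Let $v_m$ be $e_m$ plus its entropy given $\lambda$ and all colors on and above $\ell_{m+1}$. By the chain rule, both periodic sequences have average $F_*-D(\mu)$.

Apply the chain rule to a fold. By the Markov property, each step is conditioned only on $\lambda'$ and on the earlier part of its own slab. Conditioning on less cannot decrease entropy. Hence a step of $X$ from $m$ to $m+1$ contributes at least $u_m$ to the free energy, and a step from $m+1$ to $m$ contributes at least $v_m$. This gives~(ii).

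Folding onto a strip of width one shows that $u_m+v_m\le2F_*$. If $D(\mu)=0$, then equality holds for all $m$. The two kinds of steps then contribute at least $F_*\pm(u_m-F_*)$. Along any walk the terms $\pm(u_m-F_*)$ cancel, except for a sum over the interval between its endpoints. This sum is bounded, which gives~(i).
\end{proof}

\subsection{A law of large numbers}
For a function $f$ of the coloring, let $f_y$ denote its translate by $y$.

\begin{lemma}\label{l:lln}
Let $f$ depend on finitely many edges. There are an integer $L$, an equilibrium state $\nu$, a number $m_*$ and a function $\varepsilon(N)\to0$ with the following properties. Let $\Gamma$ be the lattice generated by $(3L,0)$ and $(0,\sqrt3L)$. Then $\nu(f_y)=m_*$ for all $y\in\Gamma$, and
$$
\mu\Bigl[\Bigl(\frac1{|Y|}\sum_{y\in Y}f_y-m_*\Bigr)_{\!+}\Bigr]\,\le\,\varepsilon(|Y|)
$$
for every equilibrium state $\mu$ and every finite nonempty $Y\subset\Gamma$. In particular, $\mu(f)\le m_*$.
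\end{lemma}

\begin{proof}
Cut the plane by mirrors into equilateral \emph{cells} of side $L\ge2$, so that $f$ depends only on one cell. The group $G$ generated by the reflections in these mirrors acts simply transitively on the cells and contains $\Gamma$. Let $f_Q$ be the image of $f$ in the cell $Q$. For $t>0$ put
$$
m_t=\max\bigl\{\nu(f)-D(\nu)/t\ :\ \nu\text{ is a $G$-invariant state}\bigr\}.
$$
By compactness, as $t\downarrow0$ the number $m_t$ decreases to the maximum $m_*$ of $\nu(f)$ over $G$-invariant equilibrium states. Let $\nu$ attain this maximum.

Consider a marked state in which $\lambda$ has a constant value $\lambda_Q$ on each cell. We claim that
\begin{equation}\label{e:chess}
J\,:=\,\operatorname*{average}_Q\ \E\bigl[\lambda_Q(f_Q-m_t)\bigr]-D/t\ \le\ 0.
\end{equation}
Choose one of the three directions at random, and fold onto a random row of cells in this direction, chosen uniformly within a period. By Lemma~\ref{l:fold}(ii), the mean of $J$ does not decrease. Cells which are adjacent across a mirror of the chosen direction now have equal marks, so the mean density of adjacent cells with different marks is multiplied by $2/3$. Repeat this, average over the choices and over $G$, and pass to a limit. We obtain a $G$-invariant marked state in which all marks are equal, and whose $J$ is at least the original one. For such a state \eqref{e:chess} follows from the definition of $m_t$ and from $D\geq0$.

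Now let $\mu$ and $Y$ be given, and let $A$ be the average of $f_y$ over $Y$. Identify $Y$ with a set of cells. Take a sublattice of $\Gamma$ which preserves $\mu$ and moves $Y$ to disjoint sets. Mark each translate of $Y$ with $1$ exactly when the corresponding translate of $A$ exceeds $m_t$, and mark all other cells with $0$. The marks have entropy at most $\log2$ per period, and this bounds the deficit. Thus \eqref{e:chess} gives $\mu[(A-m_t)_+]\le1/(t|Y|)$. Take $t=|Y|^{-1/2}$. The last assertion follows by taking large sets $Y$ of periods of $\mu$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:mirror}}
Let $\theta$ be the reflection in the horizontal axis, and suppose that some equilibrium state is not $\theta$-invariant. We will fold it into too many states, all distinguishable inside one box.

There is a function $f$ of finitely many edges with $|f|\le1$ and $f\circ\theta=-f$, whose mean in this state is positive. Take $L$, $\nu$ and $m_*>0$ from Lemma~\ref{l:lln}. Apply that lemma to an equilibrium state $\mu$ and to its reflection. We get the following: if $Y\subset\Gamma$, $|Y|\le N$, and the signs $\kappa_y$ satisfy $\mu(\kappa_yf_y)=m_*$ for all $y\in Y$, then
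\begin{equation}\label{e:lln}
\mu\Bigl|\sum_{y\in Y}(\kappa_yf_y-m_*)\Bigr|=o(N),\qquad\text{uniformly in $\mu$, $Y$ and the signs.}
\end{equation}
Let $M$ be an even multiple of $L$ such that $f$ depends only on the disc of radius $M/4$ around the origin. Identify $y\in\Z^2$ with the point $(3My_1,\sqrt3My_2)\in\Gamma$, and put $v(y)=3y_1+y_2$. The lines on which $y_2$ or $v$ is a half-integer are mirrors, and they avoid the supports of all $f_y$.

\smallskip\noindent\emph{Two kinds of folds.}
Fix a large integer $K$. Let $\xi=(\xi_q)_{q\in\Z}$ be a periodic sequence in $\{1,\dots,K-2\}$. Put $s(c)=-1$ if $c=Kq+\xi_q$ for some $q$, and $s(c)=1$ for all other integers $c$. The \emph{horizontal fold} uses the walk which has slope $s(c)$ on the band $|y_2-c|\le\frac12$ and fixes the band $c=0$. It sends $y$ to a point $\alpha(y)=(y_1,y_2')$, where $y_2\mapsto y_2'$ is nondecreasing, $1$-Lipschitz and onto. The new mean of $f_y$ is $s(y_2)$ times the old mean of $f_{\alpha(y)}$.

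The \emph{oblique fold} uses the walk which has slope $-1$ on the bands $|v-c|\le\frac12$ with $c\equiv K-4,\,K-3 \pmod K$, has slope $1$ elsewhere, and fixes the band $c=0$. If $v(y)=Kq+r$ with $0\le r\le K-5$, put $\beta(y)=y-(q,q)$. Otherwise leave $\beta(y)$ undefined. Where $\beta$ is defined, the new mean of $f_y$ is the old mean of $f_{\beta(y)}$. Note that $v(\beta(y))=(K-4)q+r$. Under either of the maps $\alpha,\beta$, every $z\in\Z^2$ has a preimage of sup norm at most $(1+10/K)\|z\|_\infty+10$.

Put $\eta=m_*/4$ and $k=\lfloor\eta K/15\rfloor$. Let $N=KJ$, where $J\to\infty$. Let $\xi^1,\dots,\xi^k$ be independent uniformly random sequences of period $3J$, and write $s_i,\alpha_i$ for the objects defined by $\xi^i$. Start with $\nu_0=\nu$. Obtain $\nu_i$ from $\nu_{i-1}$ by the oblique fold followed by the horizontal fold given by $\xi^i$. All these are equilibrium states.

Call $y$ \emph{good at stage $i$} if we can apply to it $\alpha_i,\beta,\alpha_{i-1},\beta,\dots,\alpha_1,\beta$ in this order, and all the signs $s_{i-1},\dots,s_1$ met on the way equal $1$. In that case $\nu_i(f_y)=s_i(y_2)m_*$.

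\smallskip\noindent\emph{Most points are good.}
We claim that for all $i$ and $c$, with probability $1-O(K^2/J)$, all but $\eta N$ of the points $(t,c)$, $0\le t<N$, are good at stage $i$.

Call a set a \emph{chain} if any two of its points differ, up to sign, by a vector $\Delta$ with $\Delta_2\le0<v(\Delta)$ and $\Delta_1<N$. The given points form a chain. In a chain the values of $v$ are distinct, and both $v$ and $y_2$ range over at most $3N$ consecutive integers. The map $\alpha$ replaces $\Delta_2$ by a number in $[\Delta_2,0]$. The map $\beta$ subtracts $(m,m)$ from $\Delta$ for some $m\ge0$, and keeps $v(\Delta)$ positive. So both maps send chains injectively to chains.

At most $12J$ points of a chain are lost because $\beta$ is undefined. Two points have images under $\beta$ in the same row only if $m=0$, so the image has at most $K$ points in each row. Consider the next sign $s_j$, which is independent of this image. The number of points with $s_j=-1$ is a sum of independent variables in $[0,K]$, indexed by $q$ modulo $3J$. Its mean is at most $N/(K-2)\le2J$. By Chebyshev's inequality it exceeds $3J$ with probability at most $2K/J$. Otherwise we lose at most $15J$ points in each round, and $15Jk\le\eta N$. This proves the claim.

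\smallskip\noindent\emph{Decoding.}
Sample the sequences $\xi^i$, and then a coloring from $\nu_k$. Fix $i$ and $0\le c<3N$. For $0\le t<N$ choose a point $y^t$ which is sent to $(t,c)$ by $\alpha_k,\beta,\dots,\alpha_{i+1},\beta$, and let $\kappa_t$ be the product of the signs met on the way. These choices depend only on $\xi^{i+1},\dots,\xi^k$. By the bound on preimages, we can arrange that all $f_{y^t}$ depend only on a fixed rhombus $V$ of perimeter at most $CMN$, where $C$ is an absolute constant.

If $(t,c)$ is good at stage $i$, then $\nu_k(\kappa_tf_{y^t})=s_i(c)m_*$. Since $(1-\eta)m_*>\eta$, the claim and \eqref{e:lln} show that $\sum_t\kappa_tf_{y^t}$ has sign $s_i(c)$ with probability $1-o(1)$. Thus each entry of $\xi^i$ can be recovered with probability $1-o(1)$ from the colors in $V$ and from $\xi^{i+1},\dots,\xi^k$. By Fano's inequality and the chain rule, the mutual information between $(\xi^1,\dots,\xi^k)$ and the colors in $V$ is at least $3Jk\log(K-2)-o(J)$.

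On the other hand, by the Gibbs property, the colors in $V$ are independent of the sequences given the colors on the boundary of $V$. Hence
$$
3k\log(K-2)\ \le\ CMK\log(n+1).
$$
This is false for large $K$. Therefore all equilibrium states are $\theta$-invariant.

\smallskip\noindent\emph{The Markov property.}
The class of equilibrium states is preserved by all symmetries of $\T$. So every equilibrium state is invariant under all reflections in mirrors, and hence under one fixed lattice of translations. Fold an equilibrium state $\mu$ onto a wide strip bordered by the mirror $\ell$. The result is an equilibrium state which agrees with $\mu$ on the strip. By the common periodicity it agrees with $\mu$ on any given finite set, once the strip is wide enough. In the fold the two sides of $\ell$ are conditionally independent, and the conditional law of each adjacent slab is the one given by $\mu$. Let the width tend to infinity. \qed

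\section{Proof of the main theorem}\label{s:proof}

A periodic measure is at most a constant times its average over all translations. We may therefore assume that $\P$ is translation-invariant. Let $\mu$ be the equilibrium state given by Lemma~\ref{l:col}.

Let $f$ be a finitely supported function on $\T$ with sum zero. For a curve $L$, let $f(L)$ be the sum of $f$ over one side of $L$. It is defined up to sign. Put
$$
\cN_p(f)\,=\,\E\sum_L|f(L)|^p,\qquad p=2,4.
$$
For a field $a$ on $\T$ we write $a(f)=\sum_uf(u)a(u)$.

\subsection{Labels}\label{ss:labels}
Take two vertices $o,o'$ joined by two parallel edges $e_+,e_-$, and attach trees to them to obtain an $n$-regular multigraph $H$. Its universal cover is $T_n$. Color the edges of $H$ properly by $1,\dots,n$. A coloring of $\T$ and one value $\varphi(0)\in H$ determine a \emph{labeling} $\varphi:\T\to H$, which sends each edge of color $j\neq0$ to an edge of color $j$ and is constant on edges of color $0$. Let $\M$ be the infinite measure under which the coloring has law $\mu$ and $\varphi(0)$ is distributed according to counting measure.

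Each color acts on the vertices of $H$ as a permutation, so the choice of the origin plays no role. Hence $\M$ is invariant under translations and reflections, and has the Gibbs property. The two sides of a mirror are conditionally independent given the colors and labels on it. If $A,B\in L^2(\M)$ depend on opposite closed sides of a mirror with reflection $\theta$, conditioning on the mirror gives
\begin{equation}\label{e:rp}
\M[A\cdot\theta A]\ge0,\qquad \M[AB]^2\le\M[A\cdot\theta A]\;\M[B^2].
\end{equation}

The regions between the curves are the vertices of a tree, whose edges are the curves. Given the curves, the labels form a simple random walk on $H$ indexed by this tree, with counting measure as its stationary measure.

We use two fields. Call a curve, or an edge of $\T$ which it crosses, \emph{special} if it corresponds to $e_+$ or $e_-$, and call the sign its \emph{flavor}. Given the curves and $\varphi$, the flavors of the special curves are independent and uniform. The \emph{height} $a:\T\to\Z$ increases by the flavor when we pass from $o$ to $o'$, decreases by it when we pass back, and does not change otherwise. It is defined up to an additive integer. Two walks in $H$ with the same endpoints are homotopic if and only if $a$ has the same increment along them.

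Next, define $\psi$ on the vertices of $H$ at distance $j$ from $\{o,o'\}$ by
$$
\psi=\pm\bigl(1-4n^{-2}(n-1)^{1-j}\bigr),
$$
with the sign $+$ on the side of $o$. This function is harmonic and nonconstant, $|\psi|\le1$, and its squared increments are summable over the edges of $H$. We also write $\psi$ for the field $\psi\circ\varphi$.

\begin{lemma}\label{l:mom}
There are constants $c_1,c_2,c,C>0$, depending only on $n$, such that for all finitely supported $f$ with sum zero,
\begin{equation}\label{e:mom}
\M[a(f)^2]=c_1\cN_2(f),\qquad\M[\psi(f)^2]=c_2\cN_2(f),\qquad\M[\psi(f)^4]\ge c\,\cN_4(f).
\end{equation}
If moreover $\sum_u|f(u)|\le2$, then
\begin{equation}\label{e:trunc}
\cN_2(f)\ \le\ C\Bigl(\M\bigl|e^{2\pi ia(f)}-1\bigr|^2+\cN_4(f)\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Condition on the curves, and explore from a root the finite subtree spanned by the support of $f$. Then $a(f)$ and $\psi(f)$ are sums of martingale differences. The term of a curve $L$ is $\pm f(L)$ times the increment across $L$. The step across $L$ is distributed as $1/n$ times counting measure on the oriented edges of $H$. This gives the two identities. The inequality in \eqref{e:mom} follows from Burkholder's inequality~\cite{Bur}, by which the fourth moment of a martingale is at least a constant times that of its square function.

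Let $X$ and $Y$ be the sums of $f(L)^2$ and $f(L)^4$ over the special curves. Then $\M X=\frac4n\cN_2(f)$ and $\M Y=\frac4n\cN_4(f)$. The average of $|e^{2\pi ia(f)}-1|^2$ over the flavors is $2-2\prod\cos(2\pi f(L))$, where the product is over the special curves. This is at least $c\min(1,X)$ if all of them have $|f(L)|\le\frac14$. Otherwise $Y\ge4^{-4}$. So $\M\min(1,X)$ is bounded by the right side of \eqref{e:trunc}.

Since $n\geq3$, the random walk on $H$ drifts away from $\{o,o'\}$. Hence, if $L$ and $L'$ are separated by $j$ curves, the event that both are special has measure at most $Ce^{-cj}$. For fixed $L$ and $j$, the sides of these curves $L'$ facing away from $L$ are disjoint, so $\sum_{L'}f(L')^2\le4$. It follows that $\M[X^2]\le C\,\M X$. Now \eqref{e:trunc} follows from the Cauchy--Schwarz inequality $(\M X)^2\le\M[\min(1,X)]\;\M[X+X^2]$.
\end{proof}

\subsection{The spectral measure}
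The quadratic form $\cN_2$ is nonnegative and translation-invariant, and $\cN_2(\delta_0-\delta_u)\le\dist(0,u)$. By the L\'evy--Khinchin representation,
$$
\cN_2(f)=\int|\wh f(k)|^2\,S(dk),\qquad \wh f(k)=\sum_uf(u)e^{ik\cdot u},
$$
where $S$ is a symmetric measure on the dual torus, with no mass at the origin and with $\int|k|^2dS<\infty$. The linear bound excludes a quadratic term. By Proposition~\ref{p:mirror} and the symmetry $k\mapsto-k$, the measure $S$ is invariant under rotation by $60^\circ$.

Write $k=(k_1,k_2)$ and $\kappa=\frac{\sqrt3}2k_2$. We use the fundamental domain $|k_1|,|\kappa|\le\pi$. For $|\lambda|<1$, let $P_\lambda$ be the probability measure on $\R/2\pi\Z$ with density proportional to $(1-2\lambda\cos\kappa+\lambda^2)^{-1}$. Let $P_1$ and $P_{-1}$ be the point masses at $0$ and $\pi$.

\begin{lemma}\label{l:spec}
\textup{(i)} Given $k_1\notin2\pi\Z$, the conditional law of $\kappa$ under $S$ is a mixture of the measures $P_\lambda$, $\lambda\in[-1,1]$.

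\noindent\textup{(ii)} If $0<10t\le r\le\pi$, then
$$
S\bigl(|k_1|\le t,\ r/2\le|\kappa|\le r\bigr)\ \le\ C\,\frac tr\;S\bigl(r/4\le|k_1|\le5r/4,\ r/8\le|\kappa|\le3r/4\bigr).
$$
In particular, $S(k_1=0)=0$.

\noindent\textup{(iii)} $S(r\le|k|\le2r)\le C$ for all $r>0$.
\end{lemma}

\begin{proof}
Let $f=\sum_{m\ge0}f_m$, where $f_m$ is supported on the $m$-th row and has sum zero. Write its Fourier transform as $\sum_mz_m(k_1)e^{im\kappa}$. By \eqref{e:rp} and \eqref{e:mom},
$$
\int\sum_{m,m'}z_m(k_1)\,\overline{z_{m'}(k_1)}\;e^{i(m+m')\kappa}\,dS\ \ge\ 0.
$$
The possible functions $z_m$ are dense in $L^2$ of the marginal of $S$ on $k_1\ne0$. So for almost every $k_1$, the Fourier coefficients of the conditional law form a bounded positive semidefinite Hankel sequence. Such a sequence is the moment sequence of a measure on $[-1,1]$, which is~(i).

The ratio of the densities of $P_\lambda$ at $\kappa$ and $\kappa'$ lies between $\frac{1-\cos\kappa'}{1-\cos\kappa}$ and $\frac{1+\cos\kappa'}{1+\cos\kappa}$. Hence the conditional density $s$ in~(i) satisfies
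\begin{equation}\label{e:harnack}
s(\kappa)\le C\max\bigl(1,(\kappa'/\kappa)^2\bigr)\,s(\kappa'),\qquad0<|\kappa|,|\kappa'|\le3\pi/4.
\end{equation}
Rotation by $60^\circ$ is the map $(k_1,\kappa)\mapsto(\frac12k_1-\kappa,\ \frac34k_1+\frac12\kappa)$. It sends the set on the left of~(ii) into the set on the right, and the image meets each vertical line in length at most $2t$. So~(ii) follows from \eqref{e:harnack}.

For small $r$, the annulus in~(iii) is covered by three rotations of the set $|k_1|\le2r$, $r/2\le|\kappa|\le2r$. By \eqref{e:harnack} its mass is at most $Cr^{-1}S(|k_1|\le2r,\ \frac12\le|\kappa|\le1)$, which is bounded by~(ii).
\end{proof}

Our goal is to prove that
\begin{equation}\label{e:goal}
\int|k|^{-c}\,dS<\infty\quad\text{for some }c>0.
\end{equation}

\subsection{Averaging over scales}
A \emph{test function} is a signed measure $f$ of total mass zero, which is the sum of a smooth compactly supported density on the plane and one on the horizontal axis. It is \emph{planar} if the second part vanishes. Put
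$$
\|f\|_*^2=\frac1{2\pi}\int_{\R^2}|\wh f(k)|^2\,\frac{dk}{|k|^2}.
$$
This is finite and invariant under dilations of the measure $f$. For $R\ge1$, let $f^R(u)$ be the $f$-measure of the set of points $z$ such that $Rz$ lies in the hexagon around $u\in\T$. By Poisson summation, on the fundamental domain,
\begin{equation}\label{e:disc}
\bigl|\wh{f^R}(k)-\wh f(Rk)\bigr|\le C_f\min(|k|,1/R).
\end{equation}
By Lemma~\ref{l:spec}(iii), the square of the right side has $S$-integral $O(1/R)$.

\begin{lemma}\label{l:scale}
Suppose that \eqref{e:goal} fails. Then there are finite measures on the scales $R\ge1$, with integrals denoted by $\langle\cdot\rangle_j$, such that as $j\to\infty$ we have $\langle1/R\rangle_j\to0$ and
$$
\bigl\langle\cN_2(f^R)\bigr\rangle_j\ \to\ \|f\|_*^2\qquad\text{for every test function }f.
$$
\end{lemma}

\begin{proof}
For $j\ge4$, put $w(R)=\min(R,T^2/R)^{1/j}$. Choose $T$ so large that $Z=\int w(1/|k|)\,dS\ge j$. This integral is finite by Lemma~\ref{l:spec}(iii). Define $\langle X\rangle_j=Z^{-1}\int_1^\infty X(R)\,w(R)\,dR/R$. Clearly $\langle1/R\rangle_j\to0$. Note that $w(R')/w(R)\le\max(R'/R,R/R')^{1/j}$.

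The probability measures $\pi_j=Z^{-1}w(1/|k|)\,S$ concentrate at the origin. Let $\vartheta$ be the argument of~$k$. Summing Lemma~\ref{l:spec}(ii) over dyadic $r$ gives $\pi_j(|\cos\vartheta|\le\delta)\le C\delta$, uniformly in $j$. Therefore
\begin{equation}\label{e:ui}
\sup_j\int|\cos\vartheta|^{-1/2}\,d\pi_j<\infty.
\end{equation}
It follows that $\pi_j'=Z^{-1}w(1/|k_1|)\,S$ differs from $\pi_j$ by $o(1)$ in total variation.

Let $\gamma$ be a limit point of the law of $\vartheta$ under $\pi_j$. It is invariant under rotation by $60^\circ$ and under $\vartheta\mapsto-\vartheta$. Put $b=e^{-\sqrt3|k_1|/2}$ and $B(z)=(z-b)/(1-bz)$. As $k\to0$ we have $\operatorname{Re}B(e^{i\kappa})^m=\cos2m\vartheta+o(1)$. By the Poisson formula,
$$
\int B(e^{i\kappa})^m\,dP_\lambda=B(\lambda)^m,\qquad\text{and}\quad B(\lambda)\in[-1,1].
$$
Lemma~\ref{l:spec}(i) applies to $\pi'_j$, since its density depends only on $k_1$. We conclude that the numbers $\int\cos2m\vartheta\,d\gamma$, $m\geq0$, are the moments of a probability measure on $[-1,1]$. The second moment is $\int\cos4\vartheta\,d\gamma$, and it vanishes by the rotational symmetry. So all moments with $m\geq1$ vanish, and $\gamma$ is uniform.

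Finally,
$$
\Bigl\langle\int|\wh f(Rk)|^2\,dS\Bigr\rangle_j=\int\pi_j(dk)\int_{|k|}^\infty\bigl|\wh f(re^{i\vartheta})\bigr|^2\;\frac{w(r/|k|)}{w(1/|k|)}\;\frac{dr}r.
$$
Since $|\wh f(k)|\le C\min(|k|,1,1/|k_1|)$, the inner integral is at most $C|\cos\vartheta|^{-1/4}$. By \eqref{e:ui} the expression tends to $\|f\|_*^2$. Now use \eqref{e:disc}.
\end{proof}

\subsection{A Liouville theorem}
We first use the bounded field $\psi$.

\begin{prop}\label{p:liou}
In the setting of Lemma~\ref{l:scale}, $\langle\cN_4(f^R)\rangle_j\to0$ for every test function $f$.
\end{prop}

\begin{proof}
Let $\Psi(z)$ be the value of $\psi$ at the vertex nearest to $Rz$. We regard $\Psi$ as a point of the unit ball of $L^\infty(\R^2)$, which is compact and metrizable in the weak-$*$ topology. Write $\M_j$ for $\langle\M[\,\cdot\,]\rangle_j$, and $\Psi(f)=\int\Psi f=\psi(f^R)$. For a planar test function $f$, the number $\M_j[\Psi(f)^2]$ is bounded in $j$.

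\smallskip\noindent\emph{Step 1.}
Let $g$ be smooth, with compact support in an open half-plane whose boundary is parallel to a mirror. Let $B$ be a function of $\Psi$ on a compact subset of the opposite open half-plane, with $\M_j[B^2]$ bounded. We claim that
\begin{equation}\label{e:harm}
\M_j\bigl[\Psi(\Delta g)\,B\bigr]\to0.
\end{equation}
Bounded ranges of $R$ contribute $o(1)$. For large $R$, apply \eqref{e:rp} to a mirror within distance one of the dilated boundary line. This offset causes an error of the same size as in \eqref{e:disc}. By Lemma~\ref{l:scale} and polarization, the first factor in \eqref{e:rp} tends to a multiple of $\int\nabla g\cdot\nabla(\theta g)$, where $\theta$ is the reflection in the boundary line. This integral is zero because the supports are disjoint.

\smallskip\noindent\emph{Step 2.}
Let $E$ be a regular hexagon with sides parallel to the mirrors, and let $3E$ be its concentric dilate. Let $h$ be a planar test function supported in $E$, and let $g$ be smooth with compact support disjoint from $3E$. We claim that
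\begin{equation}\label{e:two}
\M_j\bigl[\Psi(\Delta g)^2\,\Psi(h)^2\bigr]\to0.
\end{equation}
Let $\Lambda$ be a limit point of the finite measures $\Psi(h)^2\,\M_j$ on the unit ball. The form $\int\Psi(g_1)\Psi(g_2)\,d\Lambda$ is given by a bounded symmetric kernel $K(z,y)$. By \eqref{e:harm}, this form vanishes on a pair $(\Delta g_1,g_2)$ whenever a line parallel to a mirror strictly separates the support of $g_1$ from $E$ and from the support of $g_2$.

Let $z_0\notin3E$. Each outer unit normal of $E$ is the sum of the two adjacent ones. It follows that there are two adjacent normals $\nu_1,\nu_2$ with $\nu_i\cdot z_0>\max_E\nu_i$ for $i=1,2$. Let $g_1$ be supported in a small disc $D$ around $z_0$, and put $u(y)=\int\Delta g_1(z)K(z,y)\,dz$. Then $u$ vanishes on each of the half-planes $\{\nu_i\cdot y<\min_D\nu_i\}$, and $u$ is harmonic on each of the half-planes $\{\nu_i\cdot y>\max_D\nu_i\}$. Each half-plane of the second kind meets one of the first kind. By analyticity $u$ vanishes on all four, that is, outside a small rhombus around $z_0$.

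Thus, over $z\notin3E$, the distribution $\Delta_zK$ is supported on the diagonal. For almost every $y$, the bounded function $K(\cdot,y)$ is harmonic outside $3E\cup\{y\}$, and its singularity at $y$ is removable. Hence $\int\Psi(\Delta g)^2\,d\Lambda=0$, which proves \eqref{e:two}.

\smallskip\noindent\emph{Step 3.}
Let $f$ be planar, and let $\Lambda$ now be a limit point of $\Psi(f)^2\,\M_j$. Since $\Psi(f)$ is bounded, \eqref{e:two} shows that $\Lambda$-almost every $\Psi$ has the following property: for every hexagon $E$ with rational center and size, $\Psi$ is constant on $E$ or harmonic outside $3E$. If such a $\Psi$ were nonconstant, it would be nonconstant in every neighborhood of some point. It would then be harmonic outside this point and bounded, hence constant. So $\Psi(f)=0$ almost everywhere for $\Lambda$, and $\M_j[\Psi(f)^4]\to0$. By \eqref{e:mom}, the proposition holds for planar $f$.

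For general $f$, let $g$ be its convolution with a smooth probability density on a small disc. Then $\cN_4(f^R)\le8\,\cN_4(g^R)+C_f\,\cN_2((f-g)^R)$, and $\|f-g\|_*$ can be made arbitrarily small.
\end{proof}

\subsection{The symmetry of the double edge}
We now use the height $a$. This subsection does not assume that \eqref{e:goal} fails.

Let $p$ denote the colors and labels on the horizontal axis, viewed as a walk in $H$ which may stay in place. Let $\alpha$ be its distribution under $\M$. Let $\pi_p$ be the conditional law of a closed half-plane given $p$, which is the same for the two sides. Write $p\sim p'$ if the two walks agree outside a finite interval and are homotopic on it.

\begin{lemma}\label{l:ext}
For almost every $p$ and every $p'\sim p$, $\pi_p$-almost every configuration of the half-plane can be changed in finitely many places to a configuration with boundary $p'$.
\end{lemma}

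\begin{proof}
Lift the labeling to a Lipschitz map $\Phi$ into $T_n$. By Lemma~\ref{l:spec}(iii),
$$
\E\dist(\Phi(0),\Phi(u))\le\cN_2(\delta_0-\delta_u)\le C\log(2+|u|).
$$
Apply the Borel--Cantelli lemma to a net with a bounded number of points in each dyadic annulus. It shows that almost surely $\dist(\Phi(0),\Phi(u))\le|u|/2$ for all large $u$. The walk $p'$ has a lift which agrees with $\Phi$ at all but finitely many vertices of the axis. Prescribe this lift on the axis, and prescribe $\Phi$ outside a large half-disc. The resulting partial map does not increase distances. By the Kirszbraun property it extends to the half-plane.
\end{proof}

By Lemma~\ref{l:ext} and the Gibbs property, $\alpha$ is quasi-invariant under the relation $\sim$. Let $\varrho(p,p')$ be the Radon--Nikodym derivative for the change from $p$ to $p'$. Define a measure on pairs consisting of an upper and a lower half-plane configuration by
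$$
\widetilde\M\ =\ \int\alpha(dp)\sum_{p'\sim p}\sqrt{\varrho(p,p')}\;\pi_p\otimes\pi_{p'}.
$$
It is symmetric in the two halves, and its restriction to $p'=p$ is $\M$. For distinct edges $i,j$ of the axis, let $\mathcal D_{ij}$ be the event that both are special, and that $p$ and $p'$ differ exactly in the flavors of $i$ and $j$.

\begin{lemma}\label{l:defect}
The labels on the axis have the same distribution under $\widetilde\M$ restricted to $\mathcal D_{ij}$ as under $\M$ restricted to the event that $i$ and $j$ are crossed by the same special curve.
\end{lemma}

\begin{proof}
Let $\tau$ replace one finite pattern in a half-plane by another, changing the boundary from $p$ to $p'$. Let $w_\tau$ be the ratio of the weights, where edges on the axis have weight $\sqrt x$. Apply $\tau$ to both halves at once. The Gibbs property of $\M$ gives
$$
\varrho(p,p')\;\tau^*\pi_{p'}\otimes\tau^*\pi_{p'}\ =\ w_\tau^2\;\pi_p\otimes\pi_p
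$$
where $\tau$ is defined. A finite measure is determined by its tensor square, so $\sqrt{\varrho(p,p')}\,\tau^*\pi_{p'}=w_\tau\pi_p$. Since $\varrho$ is a cocycle, applying $\tau$ to either half alone multiplies $\widetilde\M$ by $w_\tau$.

Together with Lemma~\ref{l:ext}, this shows that $\widetilde\M$-almost every pair agrees outside a finite set with a coloring which has at most one bi-infinite path. On $\mathcal D_{ij}$ the two halves glue to a loop configuration, whose curves change color only at $i$ and $j$. The curve through $i$ is either a loop, or the unique path, whose two ends have the same color. In both cases it must change color again, so it passes through $j$.

Reverse the flavor of the finite arc of this curve between $i$ and $j$. For a loop, take the arc which leaves $i$ upwards. This is a finite change in each half, and it preserves weights and labels. It is a bijection, up to null sets, between the two events in the lemma.
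\end{proof}

Let $b$ be a smooth probability density of compact support on the horizontal axis, and let $\bar b$ be its distribution function. Define the test functions $b_c=(\cos2\pi\bar b)'$ and $b_s=(\sin2\pi\bar b)'$ on the axis. Since $b^R$ has sum one, the number $e^{2\pi ia(b^R)}$ does not depend on the additive constant in $a$.

\begin{prop}\label{p:twist}
There is a constant $C$, depending only on $n$, such that for all $b$ and $R$,
$$
\M\bigl|e^{2\pi ia(b^R)}-1\bigr|^2\ \le\ C\bigl(\cN_2(b_c^R)+\cN_2(b_s^R)\bigr).
$$
\end{prop}

\begin{proof}
For an edge $j$ of the axis, let $t_j$ be the value of $\bar b$ at $R^{-1}$ times its midpoint. Let $W$ be a finite interval of edges outside which $t_j\in\{0,1\}$. For a special edge $j$, let $\epsilon_j$ be its flavor. Put $d_j=1$ if its labels are $o,o'$ from left to right, and $d_j=-1$ otherwise. The increment of $a$ along $j$ is $d_j\epsilon_j$.

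Condition on all of $p$ except the flavors in $W$, and also on $\sum_{j\in W}d_j\epsilon_j$. The square root of the conditional law of these flavors is a unit vector $\Omega\in\bigotimes\C^2$, with one factor for each special edge of $W$. Below, squared norms are integrated over the conditioning. A map $\gamma:W\to SU(2)$ acts by a unitary operator $U(\gamma)$, which applies $\gamma_j$ to the $j$-th factor if $d_j=1$, and its complex conjugate if $d_j=-1$. In terms of the Pauli matrices, the generators of this action are
$$
Q^1(h)=\sum h_jd_j\sigma_j^1,\qquad Q^2(h)=\sum h_j\sigma_j^2,\qquad Q^3(h)=\sum h_jd_j\sigma_j^3,
$$
where $h$ is a real function supported in $W$, and the sums are over special edges.

We claim that
\begin{equation}\label{e:iso}
\|Q^1(h)\Omega\|^2=\|Q^2(h)\Omega\|^2=\|Q^3(h)\Omega\|^2=c_1\,\cN_2(\nabla h).
\end{equation}
The last equality follows from \eqref{e:mom}, because $Q^3(h)$ is multiplication by $-a(\nabla h)$. Expand the three squares. The diagonal terms agree. For $j\ne l$, the coefficient of $h_jh_l$ in the third square is the integral of $d_jd_l$ over the event that $j$ and $l$ lie on the same special curve. In the first two squares both flavors are reversed. Only reversals with $d_j\epsilon_j=-d_l\epsilon_l$ contribute, because $\sum d_j\epsilon_j$ is fixed on the support of $\Omega$. These are exactly the reversals with $p'\sim p$, and their matrix element is $d_jd_l$ in both cases. So the coefficient is the integral of $d_jd_l$ over $\mathcal D_{jl}$ with respect to $\widetilde\M$. Lemma~\ref{l:defect} now gives \eqref{e:iso}.

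For $0\le\tau\le\pi/2$, put
$$
\gamma_j(\tau)=e^{i\pi t_j\sigma^3}\,e^{i\tau\sigma^1}\,e^{-i\pi t_j\sigma^3}\,e^{-i\tau\sigma^1}.
$$
Then $\gamma_j(0)=1$ and $\gamma_j(\pi/2)=e^{2\pi it_j\sigma^3}$. Summation by parts shows that $U(\gamma(\pi/2))$ is multiplication by $e^{-2\pi ia(b^R)}$. Also,
$$
\gamma_j^{-1}\,\frac{d\gamma_j}{d\tau}\ =\ i\,e^{i\tau\sigma^1}\bigl(h_j\sigma^1-h'_j\sigma^2\bigr)e^{-i\tau\sigma^1},
\qquad h_j=\cos2\pi t_j-1,\quad h_j'=\sin2\pi t_j.
$$
The functions $h,h'$ are supported in $W$, with $\nabla h=b_c^R$ and $\nabla h'=b_s^R$. Since $U$ is unitary, integration in $\tau$ gives
$$
\bigl\|U(\gamma(\pi/2))\Omega-\Omega\bigr\|\ \le\ \frac\pi2\Bigl(\|Q^1(h)\Omega\|+\|Q^2(h')\Omega\|+\|Q^3(h')\Omega\|\Bigr).
$$
By \eqref{e:iso}, this is the required bound.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
Suppose that \eqref{e:goal} fails. Fix $b$ as above. For $\eta>0$, put $b_\eta(t)=\eta^{-1}b(t/\eta)$ and $f=b_\eta-b$. Apply Proposition~\ref{p:twist} to $b$ and to $b_\eta$. By Lemma~\ref{l:scale} and the dilation invariance of $\|\cdot\|_*$,
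$$
\limsup_{j\to\infty}\ \Bigl\langle\M\bigl|e^{2\pi ia(f^R)}-1\bigr|^2\Bigr\rangle_j\ \le\ C\bigl(\|b_c\|_*^2+\|b_s\|_*^2\bigr).
$$
Average \eqref{e:trunc} over the scales and use Proposition~\ref{p:liou}. We find that $\|f\|_*$ is bounded independently of $\eta$. However,
$$
\|f\|_*^2=\frac12\int_\R\bigl|\wh b(\eta t)-\wh b(t)\bigr|^2\,\frac{dt}{|t|}\ \longrightarrow\ \infty\qquad\text{as }\eta\to0.
$$
This contradiction proves \eqref{e:goal}. We may assume $c\le1$ there.

In particular $S$ is finite, so the expected number of curves separating $0$ from $u$ is bounded in $u$. Every loop around $0$ separates it from all distant vertices. By Fatou's lemma, the expected number of loops around $0$ is finite. Let $\Theta(u)$ be the expected number of loops which surround both $0$ and $u$. By dominated convergence, $\Theta(u)\to0$ as $u\to\infty$.

We now exclude a bi-infinite path. Since $S$ is finite and $S(k_1=0)=0$, both $\cN_2(b_c^R)$ and $\cN_2(b_s^R)$ tend to zero as $R\to\infty$. By Proposition~\ref{p:twist}, $e^{2\pi ia(b^R)}-1\to0$ in $L^2(\M)$. Modulo integers, $a(b^R)$ is a sum of terms $\pm b^R(L)$ over the special curves. For loops, take $b^R(L)$ to be the mass of the interior. Their total contribution then has squared norm $\frac4n\sum_{u,v}b^R(u)b^R(v)\Theta(u-v)$, which tends to zero. Restrict to the event that the path exists and is special. We conclude that the $b^R$-mass of either side of the path is close to $0$ or $1$, with probability tending to one on the event that the path exists.

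Let $\chi=\pm1$ on the two sides of the path, with a uniformly random global sign, and let $\chi$ be a random constant sign if there is no path. This field is stationary and $\E[\chi(b^R)^2]\to1$. By the mean ergodic theorem, $\chi$ is constant on the axis. So the path crosses no horizontal edge, and by symmetry no edge at all. Thus there is no bi-infinite path.

It follows that $\cN_2(\delta_0-\delta_u)=2\Theta(0)-2\Theta(u)$, and hence $\Theta(u)=\int\cos(k\cdot u)\,dS$. Let $g$ be a smooth probability density on the disc of radius $\frac12$. For $R\ge2$, the probability that some loop surrounds the disc of radius $R$ is at most
$$
\sum_{u,v}g^R(u)g^R(v)\Theta(u-v)=\int\bigl|\wh{g^R}\bigr|^2dS\ \le\ C\int\min\bigl(1,(R|k|)^{-2}\bigr)\,dS\ \le\ CR^{-c}.
$$
This completes the proof. \qed

\section{Applications of the main theorem}\label{s:appl}

\subsection{Maps into trees}
\begin{proof}[Proof of Corollary~\ref{c:tree}]
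Let $\P$ be a translation-invariant Gibbs measure with $x=1$, and color its curves as in Lemma~\ref{l:col}. By Theorem~\ref{t:main}, there is a unique region which lies outside all loops, and it is infinite. Call it the \emph{sea}. Let $\Phi$ be the Lipschitz map determined by the coloring and by the value $v$ on the sea. Its law is translation-invariant, and $\dist(\Phi(0),v)$ is at most the number of loops around the origin.

A finite change of the coloring alters only finitely many loops, so it leaves all distant vertices of the sea in the sea. Thus finite changes of the coloring correspond to finite changes of $\Phi$, and the Gibbs property is inherited. The value on the sea is a function of $\Phi$, so different vertices $v$ give mutually singular measures.
\end{proof}

\subsection{Finite targets}
For a finite target graph, the Lipschitz maps form a shift of finite type, and localization becomes long-range order.

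\begin{corollary}\label{c:finite}
Let $G$ be a finite connected triangle-free graph which is regular of degree $n\ge3$. Then the space of Lipschitz maps $\T\to G$ has at least $|G|$ ergodic measures of maximal entropy.
\end{corollary}

\begin{proof}
Since $G$ has no triangles, every Lipschitz map from a rhombus to $G$ lifts to the universal cover $T_n$. Hence the topological entropy is at most $F_*$, taken at $x=1$. Project the measure of Corollary~\ref{c:tree} to $G$. The coloring of a rhombus is determined by the projected map and by $\Phi(0)$. The variable $\Phi(0)$ has finite entropy, because its distance from $v$ has finite mean. So the projected measure has entropy $F_*$, and so do almost all its ergodic components. The value on the sea is a translation-invariant function of the projected map, and it can be any vertex of $G$.
\end{proof}

For example, this applies to the three-dimensional cube and to the Petersen graph.

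\section{Final remarks and open problems}\label{s:fin}

\subsection{}\label{ss:exp}
Theorem~\ref{t:main} bounds the number of loops and the discs they surround. It gives no bound on the tails of their lengths, which are expected to be exponential~\cite{PS}. Our argument also says nothing about Gibbs measures which are not periodic. A finite-size criterion valid for all $x$ would be a natural way to obtain both improvements.

\subsection{}
The assumption $n\ge3$ is used only in $\S$\ref{ss:labels}, to construct $\psi$ and to bound the return probability. Proposition~\ref{p:twist} remains valid for $n=2$, where $H$ is just the double edge. It would be interesting to treat all real $n>2$. A weighted graph can play the role of $T_n$, but for $n$ close to $2$ it has no room for a double edge.

\subsection{}
We expect that uniform homomorphisms $\Z^2\to T_n$, which are the subject of~\cite{MT}, are also localized for all $n\geq3$. The present proof does not apply to them. Their level lines can branch, and the double edge then has only an abelian continuous symmetry. More generally, it is natural to ask which $\Z^2$-Kirszbraun graphs in the sense of~\cite{CPT} admit a rough flat phase.

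\begin{thebibliography}{DGPS21}

\bibitem[AD21]{AD}
M.~Aizenman and H.~Duminil-Copin, Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models, \emph{Ann.\ of Math.}~\textbf{194} (2021), 163--235.

\bibitem[AN94]{AN}
M.~Aizenman and B.~Nachtergaele, Geometric aspects of quantum spin states, \emph{Comm.\ Math.\ Phys.}~\textbf{164} (1994), 17--63.

\bibitem[BC08]{BC}
H.-J.~Bandelt and V.~Chepoi, Metric graph theory and geometry: a survey, in \emph{Surveys on discrete and computational geometry}, AMS, Providence, RI, 2008, 49--86.

\bibitem[Bur73]{Bur}
D.~L.~Burkholder, Distribution function inequalities for martingales, \emph{Ann.\ Probab.}~\textbf{1} (1973), 19--42.

\bibitem[BK89]{BK}
R.~M.~Burton and M.~Keane, Density and uniqueness in percolation, \emph{Comm.\ Math.\ Phys.}~\textbf{121} (1989), 501--505.

\bibitem[CPT19]{CPT}
N.~Chandgotia, I.~Pak and M.~Tassy, Kirszbraun-type theorems for graphs, \emph{J.~Combin.\ Theory Ser.~B}~\textbf{137} (2019), 10--24.

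\bibitem[CPST21]{CPST}
N.~Chandgotia, R.~Peled, S.~Sheffield and M.~Tassy, Delocalization of uniform graph homomorphisms from $\Z^2$ to $\Z$, \emph{Comm.\ Math.\ Phys.}~\textbf{387} (2021), 621--647.

\bibitem[CL17]{CL}
D.~Conlon and J.~Lee, Finite reflection groups and graph norms, \emph{Adv.\ Math.}~\textbf{315} (2017), 130--165.

\bibitem[DGPS21]{DGPS}
H.~Duminil-Copin, A.~Glazman, R.~Peled and Y.~Spinka, Macroscopic loops in the loop $O(n)$ model at Nienhuis' critical point, \emph{J.~Eur.\ Math.\ Soc.}~\textbf{23} (2021), 315--347.

\bibitem[DKLM]{DKLM}
H.~Duminil-Copin, K.~K.~Kozlowski, P.~Lammers and I.~Manolescu, Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$, preprint.

\bibitem[DPSS17]{DPSS}
H.~Duminil-Copin, R.~Peled, W.~Samotij and Y.~Spinka, Exponential decay of loop lengths in the loop $O(n)$ model with large $n$, \emph{Comm.\ Math.\ Phys.}~\textbf{349} (2017), 777--817.

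\bibitem[FILS78]{FILS}
J.~Fr\"ohlich, R.~Israel, E.~H.~Lieb and B.~Simon, Phase transitions and reflection positivity~I, \emph{Comm.\ Math.\ Phys.}~\textbf{62} (1978), 1--34.

\bibitem[GL25]{GL}
A.~Glazman and P.~Lammers, Delocalisation and continuity in 2D: loop $O(2)$, six-vertex, and random-cluster models, \emph{Comm.\ Math.\ Phys.}~\textbf{406} (2025).

\bibitem[GM21a]{GM1}
A.~Glazman and I.~Manolescu, Uniform Lipschitz functions on the triangular lattice have logarithmic variations, \emph{Comm.\ Math.\ Phys.}~\textbf{381} (2021), 1153--1221.

\bibitem[GM21b]{GM2}
A.~Glazman and I.~Manolescu, Exponential decay in the loop $O(n)$ model on the hexagonal lattice for $n>1$ and $x<\frac1{\sqrt3}+\varepsilon(n)$, in \emph{In and out of equilibrium~3}, Birkh\"auser, Cham, 2021.

\bibitem[GKS90]{GKS}
S.~Goldstein, R.~Kuik and A.~G.~Schlijper, Entropy and global Markov properties, \emph{Comm.\ Math.\ Phys.}~\textbf{126} (1990), 469--482.

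\bibitem[Kui88]{Kui}
R.~Kuik, The global Markov property for equilibrium states which are determined by correlations in a strip, \emph{Comm.\ Math.\ Phys.}~\textbf{115} (1988), 177--189.

\bibitem[LT24]{LT}
P.~Lammers and M.~Tassy, Macroscopic behavior of Lipschitz random surfaces, \emph{Probab.\ Math.\ Phys.}~\textbf{5} (2024).

\bibitem[LSM61]{LSM}
E.~Lieb, T.~Schultz and D.~Mattis, Two soluble models of an antiferromagnetic chain, \emph{Ann.\ Physics}~\textbf{16} (1961), 407--466.

\bibitem[MT16]{MT}
G.~Menz and M.~Tassy, A variational principle for a non-integrable model; {\tt arXiv:1610.08103}.

\bibitem[Nie82]{Nie}
B.~Nienhuis, Exact critical point and critical exponents of $O(n)$ models in two dimensions, \emph{Phys.\ Rev.\ Lett.}~\textbf{49} (1982), 1062--1065.

\bibitem[OAI26]{OAI}
OpenAI, Gaussian free-field limits of weighted integer Lipschitz heights, preprint (2026); available at {\tt github.com/openai/math}.

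\bibitem[Pas87]{Pas}
V.~Pasquier, Two-dimensional critical systems labelled by Dynkin diagrams, \emph{Nuclear Phys.~B}~\textbf{285} (1987), 162--172.

\bibitem[Pat76]{Pat}
S.~J.~Patterson, The limit set of a Fuchsian group, \emph{Acta Math.}~\textbf{136} (1976), 241--273.

\bibitem[PS19]{PS}
R.~Peled and Y.~Spinka, Lectures on the spin and loop $O(n)$ models, in \emph{Sojourns in probability theory and statistical physics~I}, Springer, Singapore, 2019, 246--320.

\bibitem[Qiu26]{Qiu}
Z.~Qiu, Universal rotational invariance of two-point functions in cubic lattice models: Ising, Potts and $O(N)$; {\tt arXiv:2611.35889}.

\bibitem[Rue04]{Rue}
D.~Ruelle, \emph{Thermodynamic formalism} (Second Ed.), Cambridge Univ.\ Press, Cambridge, 2004.

\bibitem[She05]{She}
S.~Sheffield, Random surfaces, \emph{Ast\'erisque}~\textbf{304} (2005).

\bibitem[Wit84]{Wit}
E.~Witten, Non-abelian bosonization in two dimensions, \emph{Comm.\ Math.\ Phys.}~\textbf{92} (1984), 455--472.

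\end{thebibliography}
\end{document}
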